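# Negative surfaces, tame cones and symplectomorphism groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how the symplectomorphism group of a closed 4-manifold with $b^+=1$ changes when the symplectic form is deformed. The symplectic surfaces of negative square define a locally finite system of walls in the symplectic cone, and we prove that the homotopy type of the group is constant on each resulting cell. We also find the exact degree in which the natural comparison map fails at a wall. The proofs use a Nakai–Moishezon criterion for arbitrary tamed almost complex structures, which we derive from the $K$-symplectic cone and the Taubes–Seiberg–Witten theory.

## §1. Introduction

Let $M$ be a closed, connected, oriented 4-manifold with $b^+=1$. Fix a path component $\mathcal D$ of the space of orientation-compatible symplectic forms. The forms in $\mathcal D$ have a common canonical class $K$, and their classes lie in one component $\mathcal P$ of the cone of classes of positive square. For $\omega\in\mathcal D$, let $G_\omega$ be the group of symplectomorphisms acting trivially on $H^2(M;\mathbf R)$.

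The homotopy type of $G_\omega$ depends on $\omega$. On $S^2$-bundles over $S^2$, Gromov [Gr] and Abreu–McDuff [AM] found that it changes exactly when a new symplectic sphere of negative square appears. The stability problem asks whether surfaces of negative square account for all changes in general.

McDuff [Mc4] and Buse [Bs] studied this problem for minimal irrational ruled manifolds. Buse and J. Li conjectured a positive answer for their blow-ups and obtained results on $\pi_0$ and $\pi_1$ (see [BL]). Anjos, J. Li, T.-J. Li and Pinsonnault [ALLP] proved stability for rational manifolds with $b^-\le 9$; see also [AKP]. We solve the problem for all manifolds with $b^+=1$.

Let $\mathcal N_\omega$ be the set of classes of negative square represented by connected embedded $\omega$-symplectic surfaces, and let $\mathcal N=\bigcup_{\omega\in\mathcal D}\mathcal N_\omega$. For an integral class $A$ put
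$$g(A)=\tfrac12(A^2+K\cdot A)+1,\qquad \operatorname{cod}(A)=K\cdot A-A^2=2(g(A)-1-A^2).$$
It is known from [DLW] that $\mathcal N_\omega=\{A\in\mathcal N\mid [\omega]\cdot A>0\}$. We call the hyperplanes $A^\perp$, $A\in\mathcal N$, the walls.

**Theorem A.** *The walls are locally finite in $\mathcal P$. Let $\omega,\omega'\in\mathcal D$.*

1. *If $\mathcal N_\omega=\mathcal N_{\omega'}$, then $BG_\omega$ and $BG_{\omega'}$ are weakly homotopy equivalent, and hence so are $G_\omega$ and $G_{\omega'}$.*
2. *If $\mathcal N_\omega$ and $\mathcal N_{\omega'}$ contain the same classes with $\operatorname{cod}\le k+2$, then $\pi_kG_\omega\cong\pi_kG_{\omega'}$.*

In particular, $\pi_0$ and $\pi_1$ can change only at the walls of spheres of square $-2$ and tori of square $-1$.

When $\mathcal N_\omega\subset\mathcal N_{\omega'}$ there is a natural map $BG_\omega\to BG_{\omega'}$, defined in §4. The next result shows that it detects every wall.

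**Theorem B.** *Suppose $\mathcal N_\omega\subsetneq\mathcal N_{\omega'}$, and let $m$ be the least value of $\operatorname{cod}$ on $\mathcal N_{\omega'}\setminus\mathcal N_\omega$. Then $\pi_j(BG_{\omega'},BG_\omega)$ is trivial for $j<m$ and surjects onto $\mathbf Z$ for $j=m$.*

For rational manifolds we can say when spheres are enough.

**Theorem C.** *Let $M$ be rational.*

1. *If $\omega,\omega'\in\mathcal D$ both pair negatively with $K$, then $\mathcal N_\omega$ and $\mathcal N_{\omega'}$ differ only by classes of spheres.*
2. *If $b^-\ge 11$, there are deformation equivalent forms with $\mathcal N_{\omega'}=\mathcal N_\omega\sqcup\{A\}$, where $A$ is the class of a torus.*

The hypothesis of part 1 is automatic when $b^-\le 9$.

Earlier proofs of stability inflate along embedded $J$-holomorphic curves (see [CPP] for a careful account). To treat all homotopy groups one must allow every $J$, and the available curves may then be badly singular. We use the following criterion in place of inflation.

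**Theorem D.** *Let $J$ be tamed by a form in $\mathcal D$. A class contains a symplectic form taming $J$ if and only if it lies in $\mathcal P$ and is positive on every $J$-curve. If $J$ is compatible with some symplectic form, then every such class contains a compatible one.*

For integrable $J$ this is due to Buchdahl [Bu] and Lamari [La]. The almost complex question was raised in [LZ] and [Z], where $S^2$-bundles and rational manifolds with $b^-\le9$ are treated. The hypothesis in the last sentence always holds according to [TWZZ] and [OAI], and the latter also describes the compatible cone in terms of the tame cone. We understand that a criterion of this type is asserted in the preprint [WWZ], so we claim no priority for the statement of Theorem D. Our proof uses none of these results.

The geometric input is the mechanism with which B.-H. Li and T.-J. Li [LL] studied the symplectic genus. Reflections move a class of positive square into a $K$-symplectic cone, where wall crossing and Taubes' theorem produce curves. In [LL] these curves realize the minimal genus. Here we intersect them with positive currents, and for this purpose their singularities do no harm.

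The analysis adapts known ideas: the duality of [Su] and [HL], Lejmi's operator [Le], and the splitting of a current along a curve (compare [El]). The use of a growth bound and a square-integrable anti-invariant correction belongs to the circle of ideas in [La] and [OAI]. The passage from almost complex structures to groups is McDuff's [Mc4]. Detecting homotopy classes by counting curves in families is Kronheimer's idea [Kr], applied to tori in [SS].

**Convention.** Homology and cohomology are identified by Poincaré duality. A $J$-curve is the image of a simple $J$-holomorphic map from a closed connected Riemann surface. A class is $J$-effective if it is a sum of classes of $J$-curves.

In §2 we intersect positive currents with $J$-curves. Theorem D is proved in §3, and Theorems A, B and C in §4.

## §2. Positive currents and $J$-curves

Fix $J$ tamed by $\omega\in\mathcal D$, and a $J$-Hermitian metric with fundamental form $F$. The self-dual forms are spanned by $F$ and the $J$-anti-invariant forms. The $J$-invariant forms are spanned by $F$ and the anti-self-dual forms. Let $p$ be the orthogonal projection onto the anti-invariant forms, and let $\Delta$ be the Hodge Laplacian. The letters $c,C$ denote positive constants independent of the small parameters and of base points.

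Consider $L=p\,dd^*$ on anti-invariant forms. It equals $\frac12p\Delta$, so it is elliptic and self-adjoint. If $L\eta=0$, then $\eta$ is coclosed and self-dual, hence harmonic. The forms $\omega+s\eta$ then tame $J$ for all real $s$. Since $\mathcal P$ contains no line, $\eta=0$. Thus $L$ is invertible, and we put
$$B=dd^*L^{-1},\qquad \Pi\psi=\psi-Bp\psi .$$
The form $\Pi\psi$ is invariant and differs from $\psi$ by an exact form. It equals $\psi$ when $\psi$ is invariant.

**Lemma 2.1.** *Let $\rho=(d(x_0,\cdot)^2+\epsilon^2)^{1/2}$ with $\epsilon$ small, and let $0<s<4$. If $|\eta|+\rho|\nabla\eta|\le\rho^{-s}$, then $|B\eta|\le C_s\rho^{-s}$.*

*Proof.* The operator $B$ is a classical pseudodifferential operator of order zero. Locally it is the sum of a multiplication operator, a principal value operator with mean zero kernel of degree $-4$, and an operator with integrable kernel. Its kernel is $O(d(x,y)^{-4})$. If $\zeta$ is supported in the ball of radius $r$ about $x$, it follows that $|B\zeta(x)|\le C\sup(|\zeta|+r|\nabla\zeta|)$.

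Split $\eta$ with a cutoff at radius $r=\rho(x)/2$ about $x$. The near part contributes at most $C\rho(x)^{-s}$ to $|B\eta(x)|$. The far part contributes at most
$$C\int_{d(x,y)\ge\rho(x)/4}d(x,y)^{-4}\rho(y)^{-s}\,dy\le C_s\rho(x)^{-s}.$$
For the last inequality, treat separately the region $\rho(y)\le2\rho(x)$ and its complement, where $d(x,y)\ge\rho(y)/2$. ∎

We regard currents as distributional 2-forms and write $T\cdot\psi=\int T\wedge\psi$.

**Definition 2.2.** A *positive current* is a current $P=\xi\mu$, where $\mu$ is a finite positive measure and $\xi=F/2+\beta$, with $\beta$ anti-self-dual and $|\beta|^2\le1/2$. It is *admissible* if it vanishes on exact invariant forms.

The condition on $\xi$ says that $\xi\wedge\psi$, divided by the volume form, is an average of values $\psi(v,Jv)$ over unit vectors $v$. Closed positive currents are admissible. An example is the current of integration over a $J$-curve $\Sigma$, which we also denote by $\Sigma$.

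For admissible $P$, the formula $T\cdot\psi=P\cdot\Pi\psi$ defines a closed current. We have $T=P+Q$, where $Q$ is anti-invariant and lies in the Sobolev space $H^{-3}$. If $P$ is closed, then $Q=0$. We write $[P]$ for the class of $T$. It depends linearly on $P$, and continuously in the mass norm.

**Lemma 2.3.** *Let $\alpha\in H^2(M;\mathbf R)$.*

1. *If $\alpha$ contains no taming form, there is a closed positive $P\ne0$ with $\alpha\cdot[P]\le0$.*
2. *If $\alpha$ contains no compatible form, there is an admissible $P\neq0$ with $\alpha\cdot[P]\le0$.*

*Proof.* In the first case, use the Hahn–Banach theorem in the space of continuous 2-forms. It separates the open cone of forms positive on complex lines from the affine space of smooth closed forms in $\alpha$. The separating functional is non-negative on the cone, so it is a positive current. It is non-positive on the affine space, so it vanishes on exact forms.

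In the second case, argue in the space of continuous invariant forms. The affine space is non-empty because $\Pi$ preserves cohomology classes. ∎

**Lemma 2.4.** *If $P=\xi\mu$ is admissible, every ball of radius $\epsilon$ has $\mu$-measure at most $C\epsilon^2$.*

*Proof.* We use a regularization of Chirka's function $\log|z|+\lambda|z|$. Take normal coordinates $z$ at the center $x_0$, with $J(x_0)=i$, and a fixed cutoff $\chi$ equal to 1 near $x_0$. Put $f_1=\chi\log\rho$, $f_2=\chi\rho$ and $d^cf=-df\circ J$.

For the constant structure $i$, the Levi forms of $\log\rho$ and $\rho$ are at least $c\epsilon^2\rho^{-4}$ and $c\rho^{-1}$. Replacing $i$ by $J$ changes the Levi form of $f$ by $O(|z||\nabla^2f|+|df|)$.

The form $p\,dd^cf$ is a contraction of $df$ with the Nijenhuis tensor. Lemma 2.1 therefore gives
$$|Bp\,dd^cf_1|\le C\rho^{-1},\qquad |Bp\,dd^cf_2|\le C\rho^{-1/2}.$$
So, where $\chi=1$, the exact invariant form $\psi=\Pi dd^c(f_1+\lambda f_2)$ satisfies
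$$\psi(v,Jv)\ge c\epsilon^2\rho^{-4}+(c\lambda-C)\rho^{-1}-C\lambda\rho^{-1/2}$$
for unit vectors $v$. Elsewhere $\psi$ is bounded.

Fix $\lambda$ with $c\lambda-C\ge1$. Then $\psi(v,Jv)\ge-C'$ everywhere, and $\psi(v,Jv)\ge c'\epsilon^{-2}-C'$ on the ball. The identity $P\cdot\psi=0$ gives the bound. ∎

Let $P=\xi\mu$ and $P'=\xi'\mu'$ be admissible. Write $\tau$ for parallel transport from $y$ to a nearby point $x$, and set
$$D_t=t^{-2}\iint_{d(x,y)\le\sqrt t}|\xi(x)-\tau\xi'(y)|^2\,d\mu(x)\,d\mu'(y),\qquad
n_t(x)=t^{-1}\int e^{-d(x,y)^2/8t}\,d\mu'(y).$$
By Lemma 2.4 the functions $n_t$ are uniformly bounded. As $t\to0$ they tend to zero off the support of $\mu'$.

**Lemma 2.5.** *For small $t$,*
$$P\cdot e^{-t\Delta}P'\ge cD_t-C\int n_t\,d\mu-Ct. \tag{2.1}$$
*For all $t>0$, we have $P\cdot e^{-t\Delta}P'\ge-C$ and $\langle P,e^{-t\Delta}P\rangle\le C(1+t^{-1})$.*

*Proof.* Parallel transport preserves self-duality. Since $|F|^2=2$ and $|\beta|^2,|\beta'|^2\le 1/2$,
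$$*(\xi\wedge\tau\xi')=\tfrac14\langle F,\tau F\rangle-\langle\beta,\tau\beta'\rangle\ge\tfrac12|\xi-\tau\xi'|^2-\tfrac14|F-\tau F|^2 .$$
The last term is $O(d^2)$, where $d=d(x,y)$.

By [BGV, Chapter 2], the heat kernel has the form
$$k_t\,(a\tau+O(t))+O(t),\qquad k_t=(4\pi t)^{-2}e^{-d^2/4t},$$
where $a(x,y)\ge0$ is smooth, is supported near the diagonal, and equals 1 on it. As $(d^2+t)k_t\le Ct^{-1}e^{-d^2/8t}$, integration gives (2.1).

For small $t$ the other two bounds follow from (2.1), the kernel formula and Lemma 2.4. For $t$ bounded away from zero the kernel is bounded. ∎

Put $S=(1+\epsilon^2\Delta)^{-2}$. This operator is self-adjoint, commutes with $d$ and $*$, and preserves cohomology classes. Also
$$S^2=\tfrac16\int_0^\infty s^3e^{-s}\,e^{-s\epsilon^2\Delta}\,ds. \tag{2.2}$$
With $\|\cdot\|$ the $L^2$ norm, Lemma 2.5 gives
$$\int SP\wedge SP\ge-C,\qquad \|SP\|\le C/\epsilon. \tag{2.3}$$

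**Lemma 2.6.** *If $P$ is admissible, then $Q\in L^2$. For every $J$-curve $\Sigma$,*
$$[P]\cdot[\Sigma]=\lim_{\epsilon\to0}P\cdot S^2\Sigma .$$

*Proof.* The symbol of $\Delta$ is scalar, so the two terms of
$$[S^{-1},p]=2\epsilon^2[\Delta,p]+\epsilon^4[\Delta^2,p]$$
have orders at most 1 and 3. For $0\le k\le4$ the norm of $S:H^{-k}\to L^2$ is at most $C\epsilon^{-k}$. From $[p,S]=S[S^{-1},p]S$ we obtain
$$\|[p,S]X\|\le C\epsilon\|SX\|\qquad\text{for }X\in H^{-4}. \tag{2.4}$$

Since $pP=0$ and $pQ=Q$, this gives $\|pSP\|\le C$ and $\|(1-p)SQ\|\le C\epsilon\|SQ\|$. Together with (2.3), these imply $|\langle SP,SQ\rangle|\le C\|SQ\|$. The form $SQ$ is self-dual, so
$$[P]^2=\int ST\wedge ST\ge-C-C\|SQ\|+\|SQ\|^2 .$$
Thus $\|SQ\|$ is bounded as $\epsilon\to0$, and $Q\in L^2$.

Next,
$$[P]\cdot[\Sigma]=P\cdot S^2\Sigma+\langle Q,pS^2\Sigma\rangle .$$
The forms $pS^2\Sigma=[p,S]S\Sigma+SpS\Sigma$ are bounded in $L^2$, by (2.3) and (2.4) applied to $\Sigma$. They converge as distributions to $p\Sigma=0$. Hence they converge weakly to zero in $L^2$, and the last term tends to zero. ∎

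We can now prove the result for which this section was designed.

**Proposition 2.7.** *Let $P=\xi\mu$ be admissible and let $\Sigma$ be a $J$-curve, with arbitrary singularities.*

1. *If $\mu(\Sigma)=0$, then $[P]\cdot[\Sigma]\ge0$.*
2. *The restriction $1_\Sigma P$ equals $b\Sigma$ for a constant $b\ge0$.*

*Proof.* Take $P'=\Sigma$ in Lemma 2.5. If $\mu(\Sigma)=0$, then $\int n_t\,d\mu\to0$ by dominated convergence. Part 1 follows from (2.1), (2.2), Fatou's lemma and Lemma 2.6.

For part 2, Lemma 2.6 shows that $P\cdot S^2\Sigma$ is bounded above. In (2.2), use (2.1) for $1\le s\le2$ and the lower bound $-C$ for the other $s$. Since $D_{s\epsilon^2}\ge D_{\epsilon^2}/4$ for $1\le s\le 2$, we find that $D_t$ is bounded as $t\to0$.

Near a non-singular point of $\Sigma$, choose coordinates $(z,w)\in\mathbf R^2\times\mathbf R^2$ with $\Sigma=\{w=0\}$. There $\xi'=f(z)\,dw_1\wedge dw_2$, and we extend $\xi'$ to the chart by this formula. If $|w(x)|\le\epsilon$, a ball of radius $C\epsilon$ about $x$ meets $\Sigma$ in area at least $c\epsilon^2$. The bound on $D_t$ therefore gives, on a smaller chart,
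$$\int_{|w|\le\epsilon}|\xi-\xi'|^2\,d\mu\le C\epsilon^2. \tag{2.5}$$
In particular $\xi=\xi'$ at $\mu$-almost every point of $\Sigma$ in this chart.

Let $\chi_\epsilon(w)$ equal 1 for $|w|\le\epsilon/2$ and 0 for $|w|\ge\epsilon$, with $|d\chi_\epsilon|\le C/\epsilon$. For a 1-form $\gamma$ supported in the chart,
$$0=T\cdot(\chi_\epsilon\,d\gamma)+P\cdot(d\chi_\ep\wedge\gamma)+Q\cdot(d\chi_\epsilon\wedge\gamma).$$
The first term tends to $(1_\Sigma P)\cdot d\gamma$. The third tends to zero, because $Q\in L^2$, the forms $d\chi_\epsilon$ are bounded in $L^2$, and the volume of their support tends to zero. Since $\xi'\wedge d\chi_\epsilon=0$, inequality (2.5) and the Cauchy–Schwarz inequality bound the second term by
$$C\,\mu(\{\epsilon/2\le|w|\le\epsilon\})^{1/2}.$$
This tends to zero as well, because $\mu$ is finite.

Hence $(1_\Sigma P)\cdot d\gamma=0$. Taking $\gamma=\phi(z)\,dz_j$ near $\Sigma$, we see that $\mu|_\Sigma$ is locally a constant multiple of area. The non-singular part of $\Sigma$ is connected, and the finitely many singular points carry no mass by Lemma 2.4. Part 2 follows. ∎

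## §3. The $K$-symplectic cone and the tame cone

Let $\mathcal E$ be the set of classes of embedded $\omega$-symplectic spheres of square $-1$. We use two facts, valid for every $J$ tamed by a form in $\mathcal D$.

* The set $\mathcal E$ is independent of $\omega\in\mathcal D$, and its elements are $J$-effective [Mc1].
* Suppose an integral class $e\in\mathcal P$ is positive on $\mathcal E$, that is, $e$ lies in the $K$-symplectic cone. Then all large multiples of $e$ are $J$-effective.

The second fact follows from the non-vanishing of the Gromov–Taubes invariants of these multiples and Gromov compactness. The non-vanishing is proved in [LLiu, §4], using wall crossing and Taubes' theorem [T]. See also [DLW, §2].

**Lemma 3.1.** *If a real class $r$ is non-negative on every $J$-curve, then $r\in\overline{\mathcal P}$.*

*Proof.* Let $e\in\mathcal P$ be an integral class which is orthogonal to no integral class of square $-1$. The rays through such classes are dense in $\mathcal P$.

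If $e\cdot E<0$ for some $E\in\mathcal E$, replace $e$ by its reflection $e'=e+2(e\cdot E)E$. This is another such class, and
$$e=e'+2|e\cdot E|E,\qquad e'^2=e^2,\qquad [\omega]\cdot e'<[\omega]\cdot e .$$
Only finitely many integral classes in $\mathcal P$ have area below a given bound, so the process stops.

Thus $e$ is the sum of a class in the $K$-symplectic cone and elements of $\mathcal E$. A positive multiple of $e$ is therefore $J$-effective, and $r\cdot e\ge0$. By density, $r$ is non-negative on $\mathcal P$. Since $b^+=1$, the cone $\overline{\mathcal P}$ is its own dual. ∎

*Proof of Theorem D.* The forms taming $J$ make up a convex set, so they all belong to $\mathcal D$. Their classes lie in $\mathcal P$ and are positive on $J$-curves.

Conversely, let $\alpha\in\mathcal P$ be positive on all $J$-curves. We claim that an admissible $P=\xi\mu$ with $\alpha\cdot[P]\le0$ must have $[P]=0$.

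Two distinct $J$-curves meet in a finite set, which is $\mu$-null by Lemma 2.4. So at most countably many curves $\Sigma_i$ have positive measure. By Proposition 2.7(2),
$$P=\sum_ib_i\Sigma_i+R,\qquad b_i>0,$$
where the series converges in mass and $R$ is a positive current giving no mass to any $J$-curve. Being a difference of admissible currents, $R$ vanishes on exact invariant forms and is admissible.

By Proposition 2.7(1) and Lemma 3.1, $[R]\in\overline{\mathcal P}$. The light cone lemma gives $\alpha\cdot[R]\ge0$, with equality only if $[R]=0$. Hence $\alpha\cdot[P]\le0$ forces the sum to be empty and $[R]$ to vanish. This proves the claim.

If $\alpha$ contained no taming form, Lemma 2.3(1) and the claim would give a closed positive $P\neq0$ with $[P]=0$. But $[P]\cdot[\omega]=P\cdot\omega>0$.

Now suppose $\omega$ is compatible with $J$. Then $\Pi\omega=\omega$, so $[P]\cdot[\omega]=P\cdot\omega>0$ for every admissible $P\ne0$. By Lemma 2.3(2) and the claim, $\alpha$ contains a compatible form. ∎

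## §4. The symplectomorphism groups

For $u\in\mathcal P$, put $\mathcal N_u=\{A\in\mathcal N\mid u\cdot A>0\}$.

**Lemma 4.1.** *The walls are locally finite in $\mathcal P$. Consequently $\mathcal N_u$ and $\mathcal N_{u'}$ differ by finitely many classes.*

*Proof.* Fix a norm on $H^2(M;\mathbf R)$ and a compact subset of $\mathcal P$. If $A^\perp$ meets this subset, then $-A^2\ge c|A|^2$, because $b^+=1$. On the other hand, $g(A)\ge0$ gives
$$-A^2\le2+K\cdot A\le2+C|A|.$$
So $|A|$ is bounded. For the second statement, apply this to the segment from $u$ to $u'$. ∎

Let $\mathcal J$ be the space of almost complex structures tamed by forms in $\mathcal D$. It is open and path connected. We recall some standard properties of $J$-curves ([Mc2], [We]).

* A $J$-curve can be perturbed to a positively immersed symplectic surface, whose double points can then be smoothed. So the class of a $J$-curve of negative square belongs to $\mathcal N$.
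* A $J$-curve in the class $A$ has geometric genus $h\le g(A)$, with equality exactly when it is embedded.
* In a generic $j$-parameter family of almost complex structures, the simple curves of class $A$ and genus $h$ form an oriented manifold of dimension
$$j-\operatorname{cod}(A)-2(g(A)-h). \tag{4.1}$$

On $\mathcal N$, the number $\operatorname{cod}(A)$ is even and non-negative, and it vanishes exactly on $\mathcal E$.

Let $\mathcal S_u\subset\mathcal D$ be the space of forms in the class $u$. Let $\mathcal J_u\subset\mathcal J$ be the open set of structures tamed by one of them. Write $\Gamma$ for the group of diffeomorphisms which preserve $\mathcal D$ and act trivially on $H^2(M;\mathbf R)$.

**Proposition 4.2.** *Let $u\in\mathcal P$ be positive on $\mathcal E$.*

1. *A structure $J\in\mathcal J$ lies in $\mathcal J_u$ if and only if the classes of its curves of negative square all belong to $\mathcal N_u$.*
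2. *The spaces $\mathcal J_u$ and $\mathcal S_u$ are non-empty and path connected.*
3. *For $\omega\in\mathcal S_u$, the space $BG_\omega$ is weakly equivalent to $E\Gamma\times_\Gamma\mathcal J_u$.*

*Proof.* The class of a curve of non-negative square is a non-zero element of $\overline{\mathcal P}$, so $u$ is positive on it. Part 1 is therefore a restatement of the first assertion of Theorem D.

By (4.1), the only curves of negative square along a generic path in $\mathcal J$ have classes in $\mathcal E$. Such a path lies in $\mathcal J_u$, by part 1. Hence $\mathcal J_u$ is non-empty and path connected.

The pairs $(\omega,J)$ with $\omega$ taming $J$ form an open subset of $\mathcal S_u\times\mathcal J_u$. Both projections are $\Gamma$-equivariant and have contractible fibers, and they are weak equivalences (see [Mc4, §2]). This proves part 2, and recovers the deformation-to-isotopy theorem of [Mc3] and [LLiu].

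By Moser's theorem, the orbit map $\Gamma\to\mathcal S_u$ is now a principal $G_\omega$-bundle. Part 3 follows. ∎

If $\mathcal N_u\subset\mathcal N_{u'}$, then $\mathcal J_u\subset\mathcal J_{u'}$. This inclusion defines the map $BG_\omega\to BG_{\omega'}$ of the introduction, and
$$\pi_j(BG_{\omega'},BG_\omega)\cong\pi_j(\mathcal J_{u'},\mathcal J_u). \tag{4.2}$$

**Lemma 4.3.** *For each $A\in\mathcal N$ there is a $J_0\in\mathcal J$ with the following properties.*

1. *The class $A$ is represented by an embedded $J_0$-curve $\Sigma$ whose normal Cauchy–Riemann operator is injective.*
2. *Every other $J_0$-curve of negative square has its class in $\mathcal E$.*

*Proof.* Choose $\omega_1\in\mathcal D$ and a connected embedded $\omega_1$-symplectic surface $\Sigma$ in the class $A$. Identify a small closed tubular neighborhood $U$ of $\Sigma$ with a disc bundle in a holomorphic line bundle of degree $A^2$, in such a way that $\omega_1$ tames its complex structure. The bundle has negative degree, so it has no non-zero holomorphic section. This gives part 1.

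Extend the complex structure to a generic $\omega_1$-tamed $J_0$. A curve other than $\Sigma$ contained in $U$ would represent a positive multiple of $A$. It would then meet $\Sigma$ negatively, which is impossible. So every other curve leaves $U$, and transversality applies to it. Part 2 follows from (4.1) with $j=0$. ∎

If $\omega\in\mathcal D$ is positive on $A$, then $J_0\in\mathcal J_{[\omega]}$ by Proposition 4.2(1). Thus $\Sigma$ is symplectic for a form isotopic to $\omega$. This recovers the equality $\mathcal N_\omega=\mathcal N_{[\omega]}$ of [DLW].

*Proof of Theorem A.* Local finiteness is Lemma 4.1. Put $u=[\omega]$ and $u'=[\omega']$. Under the hypothesis of part 1 we have $\mathcal J_u=\mathcal J_{u'}$, and Proposition 4.2(3) applies.

For part 2, let $j\le k+2$, and perturb a given map
$$(D^j,\partial D^j)\to(\mathcal J_u,\mathcal J_u\cap\mathcal J_{u'})$$
to a generic one. By (4.1), every curve of negative square in this family has $\operatorname{cod}\le k+2$. Its class lies in $\mathcal N_u$, and hence in $\mathcal N_{u'}$. So the whole family lies in $\mathcal J_u\cap\mathcal J_{u'}$.

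The inclusion of this intersection in $\mathcal J_u$ is therefore $(k+2)$-connected. The same holds for its inclusion in $\mathcal J_{u'}$. Passing to homotopy quotients by $\Gamma$, we get $\pi_{k+1}BG_\omega\cong\pi_{k+1}BG_{\omega'}$, which is the assertion. ∎

*Proof of Theorem B.* Again put $u=[\omega]$ and $u'=[\omega']$. The preceding argument and (4.2) give the vanishing for $j<m$. Note that $m\ge2$, since $\mathcal E\subset\mathcal N_u$.

Among the finitely many classes in $\mathcal N_{u'}\setminus\mathcal N_u$ with $\operatorname{cod}=m$, choose one, $A$, for which $u'\cdot A$ is least. We will count curves in this class.

*Compactness.* Consider a generic compact family in $\mathcal J_{u'}$ with at most $m+1$ parameters, and a stable curve of class $A$ and arithmetic genus $g(A)$ in this family. As $u\cdot A\le0$, the simple curve underlying some component has a class $A_1$ with $u\cdot A_1\le0$. Then $A_1\in\mathcal N_{u'}\setminus\mathcal N_u$.

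By (4.1), $\operatorname{cod}(A_1)\le m+1$, so by parity $\operatorname{cod}(A_1)=m$. Our choice of $A$ gives $u'\cdot A_1\ge u'\cdot A$. All non-constant components have positive $u'$-area. Hence this component is the only non-constant one, it is simple, and $A_1=A$.

By (4.1) again, its geometric genus is $g(A)$. So the stable curve is smooth and embedded. Gromov's theorem now shows that the parametrized space of embedded curves in the class $A$ is compact.

No $J\in\mathcal J_u$ has a curve in the class $A$. The signed count of embedded curves in this class, over generic $m$-discs, is therefore invariant under homotopies of pairs. It is additive, so it defines a homomorphism
$$\pi_m(\mathcal J_{u'},\mathcal J_u)\to\mathbf Z .$$

*Surjectivity.* Take $J_0$ and $\Sigma$ from Lemma 4.3. Then $J_0\in\mathcal J_{u'}$. The cokernel of the normal operator has dimension $2(g(A)-1-A^2)=m$, and variations of the almost complex structure map onto it. Choose a family $J_s$, with $s$ in a small $m$-disc, whose derivative at $0$ maps isomorphically onto this cokernel.

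Since $A^2<0$, any stable $J_0$-curve in the class $A$ contains $\Sigma$. If its arithmetic genus is $g(A)$, then comparing areas and genera shows that it equals $\Sigma$. Stable $J_s$-curves of this class and genus must therefore converge smoothly to $\Sigma$ as $s\to0$. By the implicit function theorem, over a sufficiently small disc the only such curve is $\Sigma$, at $s=0$, and it is cut out transversely.

Perturb this disc slightly so that it and its boundary are generic. The count remains $\pm1$. The boundary has dimension $m-1$, so by (4.1) it has no curves with classes in $\mathcal N_{u'}\setminus\mathcal N_u$. By Proposition 4.2(1) it lies in $\mathcal J_u$. Since $\mathcal J_u$ is path connected, we obtain an element of $\pi_m(\mathcal J_{u'},\mathcal J_u)$ with count $\pm1$. ∎

*Proof of Theorem C.* On a rational manifold, the wall crossing formula ([KM], [LLiu]) and Taubes' theorem have the following consequence. If $e$ is integral and $e^2-K\cdot e\ge0$, then one of the classes $e$ and $K-e$ has non-negative area for every form in $\mathcal D$.

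Let $A\in\mathcal N$ have $g(A)\ge1$, and take $e=K+A$. Then
$$e^2-K\cdot e=2g(A)-2\ge0.$$
The class $K-e=-A$ has negative area for some form in $\mathcal D$. Hence $[\omega]\cdot A\ge-K\cdot[\omega]$ for every $\omega\in\mathcal D$. So $A$ belongs to $\mathcal N_\omega$ whenever $K\cdot[\omega]<0$, and part 1 follows.

For part 2, blow up $n\ge11$ points of $CP^2$, exactly eleven of which lie on a smooth cubic. Let $\mathcal D$ contain the Kähler forms of this surface. The proper transform of the cubic is a torus in the class $A=3H-E_1-\dots-E_{11}$, so $A\in\mathcal N$. For small $\delta>0$, consider
$$u_0=11H-3(E_1+\dots+E_{11})-\delta(E_{12}+\dots+E_n).$$
This class has positive square and is orthogonal to $A$.

Recall that $aH-\sum b_iE_i$ is *reduced* if $b_1\ge\dots\ge b_n\ge0$ and $a\ge b_1+b_2+b_3$. Reduced classes are non-negative on $\mathcal E$ by [LL, Lemma 3.4(3)]. Every class near $u_0$ is reduced after a permutation of the $E_i$, so all these classes are strictly positive on $\mathcal E$.

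The class $A$ is primitive, and $g(kA)=1+k-k^2$. Hence $A$ is the only element of $\mathcal N$ with the wall $A^\perp$. By Lemma 4.1 we can choose $u\in A^\perp$ near $u_0$ and on no other wall. Take $u'$ sufficiently close to $u$ with $u'\cdot A>0$. By Proposition 4.2(2), both classes contain forms in $\mathcal D$, and $\mathcal N_{u'}=\mathcal N_u\sqcup\{A\}$. ∎

We end with two remarks. First, replacing $\Gamma$ by $\mathrm{Diff}_0(M)$ proves Theorems A and B for the groups $\mathrm{Symp}(M,\omega)\cap\mathrm{Diff}_0(M)$, which are the ones studied in [Mc4] and [BL].

Second, we have not determined $\mathcal N$ in general. However, the proof of Lemma 4.1 uses only the inequalities $A^2<0$ and $g(A)\ge0$. The integral classes satisfying them define a locally finite arrangement which refines ours and can be computed from $K$ and the intersection form. By Theorem A, the homotopy type of $G_\omega$ is constant on each of its cells.

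## Reference

[AKP] S. Anjos, J. Kędra and M. Pinsonnault, Embedding more than 8 symplectic balls in $CP^2$, arXiv:2605.24161.

[ALLP] S. Anjos, J. Li, T.-J. Li and M. Pinsonnault, Stability of the symplectomorphism groups of rational surfaces, Math. Ann. 389 (2024).

[AM] M. Abreu and D. McDuff, Topology of symplectomorphism groups of rational ruled surfaces, J. Amer. Math. Soc. 13 (2000), 971–1009.

[BGV] N. Berline, E. Getzler and M. Vergne, Heat kernels and Dirac operators, Springer, 1992.

[BL] O. Buse and J. Li, Chambers in the symplectic cone and stability of symplectomorphism group for ruled surface, preprint, 2022.

[Bs] O. Buse, Negative inflation and stability in symplectomorphism groups of ruled surfaces, J. Symplectic Geom. 9 (2011), 147–160.

[Bu] N. Buchdahl, On compact Kähler surfaces, Ann. Inst. Fourier 49 (1999), 287–302.

[CPP] P. Chakravarthy, J. Payette and M. Pinsonnault, $J$-tamed inflation via tame to compatible deformations, preprint, 2024.

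[DLW] J. Dorfmeister, T.-J. Li and W. Wu, Stability and existence of surfaces in symplectic 4-manifolds with $b^+=1$, arXiv:1407.1089.

[El] F. Elkhadhra, $J$-pluripolar subsets and currents on almost complex manifolds, Math. Z. 264 (2010), 399–422.

[Gr] M. Gromov, Pseudo holomorphic curves in symplectic manifolds, Invent. Math. 82 (1985), 307–347.

[HL] R. Harvey and H. B. Lawson, An intrinsic characterization of Kähler manifolds, Invent. Math. 74 (1983), 169–198.

[KM] P. Kronheimer and T. Mrowka, The genus of embedded surfaces in the projective plane, Math. Res. Lett. 1 (1994), 797–808.

[Kr] P. Kronheimer, Some non-trivial families of symplectic structures, preprint.

[La] A. Lamari, Le cône kählérien d'une surface, J. Math. Pures Appl. 78 (1999), 249–263.

[Le] M. Lejmi, Stability under deformations of extremal almost-Kähler metrics in dimension 4, Math. Res. Lett. 17 (2010), 601–612.

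[LL] B.-H. Li and T.-J. Li, Symplectic genus, minimal genus and diffeomorphisms, Asian J. Math. 6 (2002), 123–144.

[LLiu] T.-J. Li and A.-K. Liu, Uniqueness of symplectic canonical class, surface cone and symplectic cone of 4-manifolds with $b^+=1$, J. Differential Geom. 58 (2001), 331–370.

[LZ] T.-J. Li and W. Zhang, Almost Kähler forms on rational 4-manifolds, Amer. J. Math. 137 (2015), 1209–1256.

[Mc1] D. McDuff, The structure of rational and ruled symplectic 4-manifolds, J. Amer. Math. Soc. 3 (1990), 679–712.

[Mc2] D. McDuff, Singularities and positivity of intersections of $J$-holomorphic curves, in Holomorphic curves in symplectic geometry, Birkhäuser, 1994.

[Mc3] D. McDuff, From symplectic deformation to isotopy, in Topics in symplectic 4-manifolds, Int. Press, 1998.

[Mc4] D. McDuff, Symplectomorphism groups and almost complex structures, in Essays on geometry and related topics, Monogr. Enseign. Math. 38, 2001.

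[OAI] OpenAI, Taming implies compatibility on four-manifolds, preprint, 2026, github.com/openai/math.

[SS] V. Shevchishin and G. Smirnov, Elliptic diffeomorphisms of symplectic 4-manifolds, J. Symplectic Geom. 18 (2020).

[Su] D. Sullivan, Cycles for the dynamical study of foliated manifolds and complex manifolds, Invent. Math. 36 (1976), 225–255.

[T] C. H. Taubes, Seiberg–Witten and Gromov invariants for symplectic 4-manifolds, Int. Press, 2000.

[TWZZ] Q. Tan, H. Wang, J. Zhou and P. Zhu, On tamed almost complex four-manifolds, Peking Math. J. 5 (2022).

[We] C. Wendl, Holomorphic curves in low dimensions, Lecture Notes in Math. 2216, Springer, 2018.

[WWZ] H. Wang, K. Wang and P. Zhu, On closed almost complex four manifolds, preprint, 2023.

[Z] W. Zhang, The curve cone of almost complex 4-manifolds, Proc. London Math. Soc. 115 (2017), 1227–1275.
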